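\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gt}{\mathrm{G}_2}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hook}{\mathbin{\llcorner}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

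\title{Existence of coassociative submanifolds in compact $\Gt$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article proves that every compact manifold with holonomy $\Gt$ contains infinitely many compact immersed coassociative submanifolds. Their union is dense and their classes span the fourth rational homology group. More generally, on a compact $7$-manifold with a closed $\Gt$-structure, every rational class that contains a strictly positive $3$-form has a multiple which is Poincar\'e dual to a coassociative submanifold. No symmetry or degeneration is assumed, and the $\Gt$-structure is not perturbed.
\end{abstract}

\section{Introduction}

A $7$-manifold $Y$ with a torsion-free $\Gt$-structure $\phi$ has two kinds of calibrated submanifolds: associative ones of dimension three, and coassociative ones of dimension four, on which $\phi$ vanishes~\cite{HL82}. Coassociatives minimise volume in their homology class and are expected to arise as limits of $\Gt$-monopoles~\cite{DS}. They also enter the description of the period domain proposed by Halverson and Morrison~\cite{HM}, to which each compact coassociative $M$ contributes the inequality $\int_M *\phi>0$. With this proposal in mind, Dwivedi, Platt, and Walpuski~\cite{DPW} found associatives, and Gutwein~\cite{Gut} coassociatives, that collapse in the orbifold limit of Joyce's generalised Kummer construction.

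Behind these developments lies a more basic question. Does a given compact $\Gt$-manifold contain any compact coassociatives, and which homology classes do they represent? The second part belongs to the analogues of the Hodge conjecture discussed by Harvey and Lawson~\cite[Section~6]{HL09}. We prove the following (Corollary~\ref{cor:main}).

\begin{quote}\itshape
Every compact manifold $Y$ with holonomy $\Gt$ contains infinitely many compact coassociative submanifolds. Their union is dense and their classes span $H_4(Y,\mathbb{Q})$.
\end{quote}

As in~\cite{Gut}, submanifolds are smooth and immersed. The statement follows from Theorem~\ref{thm:main}, which holds for every closed $\Gt$-structure on a compact manifold. It says that the class of a closed, strictly positive $3$-form, if rational, has a multiple which is dual to a coassociative. This applies to $[\phi]$ whenever it is rational, in analogy with Donaldson's theorem on symplectic hypersurfaces~\cite{Don}. For rational classes $a$ near $[\phi]$, the evident necessary condition $a\cup[\phi]=0$ turns out to be sufficient.

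The article is organised as follows. Section~\ref{sec:background} collects background material. In Section~\ref{sec:approx} we construct a closed immersed $4$-manifold $X\to Y$ in a multiple of the given class, on which $\phi$ has a small primitive. At a very small scale $X$ looks like a complex surface in a hyperplane of $\R^7$, except along certain tori, where it is nearly branched. This part is mainly topological. The curvature of $X$ near the tori is so large that the error cannot be removed by a direct perturbation.

Section~\ref{sec:perturb} removes the error by changing the topology of $X$. If two pieces of $X$ meet along a small circle, then a circle of Lawlor necks joining them acts on each piece as a dipole source in the linearised equation. Lemma~\ref{lem:cluster} exhibits four pieces and four circles for which the effect of these dipoles cancels on three of the pieces and is prescribed on the fourth. We place such clusters densely on $X$ and choose the sizes of the necks by a fixed point argument. The clusters absorb the error locally, so that almost none of it reaches the tori. Section~\ref{sec:examples} gives consequences and examples, and Appendix~\ref{sec:neck} contains the estimate for a single neck.

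The earlier compact coassociatives in compact manifolds with holonomy $\Gt$ known to us are fixed sets of involutions~\cite{Joy96}, or lie in manifolds close to a degenerate limit, such as Kummer constructions~\cite{Gut} and twisted connected sums~\cite{Lot,Eng}. See~\cite[Chapter~12]{Joy07} for a survey. Several of our tools have precedents. Cobordism with bounded geometry is developed in~\cite{CDMW}, and we use a form of Eliashberg's folding theorem~\cite{Eli}. Our resolution of branch tori is a formal, coassociative version of He's branched deformations of special Lagrangians~\cite{He}. The idea of smoothing an intersection of coassociatives by a circle of Lawlor necks is, to our knowledge, due to Kapouleas and Lotay; such intersections are also studied in~\cite{Galt}. We prove the versions that we need.

\section{Background}\label{sec:background}

\subsection{Coassociative planes and submanifolds}\label{sub:coass}

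Throughout, $Y$ is a closed connected $7$-manifold and $\phi$ is a closed $\Gt$-structure. The linear model is $\R^7=\R e_0\oplus\C^3$ with
\[ \phi=e^0\wedge\tfrac i2\textstyle\sum_j \dd z_j\wedge\dd\bar z_j+\Re(\dd z_1\wedge\dd z_2\wedge\dd z_3),\qquad \langle u\times v,w\rangle=\phi(u,v,w). \]
Coassociative planes are oriented by $*\phi$. They form the space $\Gr=\Gt/\mathrm{SO}(4)$, which is simply connected and has the rational homology of $\mathbb{HP}^2$. The stabiliser of a plane acts on it as its full rotation group. Every unit vector $n$ turns $n^\perp$ into a copy of $\C^3$ via $v\mapsto n\times v$. An oriented $2$-plane $\Pi=u\wedge v$ is a complex line in $n(\Pi)^\perp$, where $n(\Pi)\coloneqq u\times v$. The coassociative planes containing $\Pi$ are the complex planes in $n(\Pi)^\perp$ containing it.

For $\xi\in\Gr$ let $*\xi$ be the $3$-form with $\alpha\wedge*\xi=\alpha(\xi)\,\mathrm{vol}$ for all $4$-forms $\alpha$.

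\begin{definition}\label{def:positive}
A $3$-form $\tau$ on $Y$ is \emph{strictly positive} if $\tau=\int_{\Gr}f(\xi)\,{*\xi}\,\dd\xi$ for a smooth function $f>0$ on the bundle of coassociative planes of $Y$. We also regard $\tau$ as the current $\alpha\mapsto\int_Y\alpha\wedge\tau$.
\end{definition}

\begin{example}\label{ex:positive}
The average of $*\xi$ is $\phi/7$. The forms $*\xi$ lie in $\ker(\cdot\wedge\phi)=\Lambda^3_1\oplus\Lambda^3_{27}$, and span it because $\Lambda^3_{27}$ is irreducible. Hence every $\tau$ that satisfies $\tau\wedge\phi=0$ and is sufficiently $C^0$-close to $\phi$ is strictly positive.
\end{example}

Let $\iota\colon M\to Y$ be an immersed oriented $4$-manifold whose tangent planes are close to $\Gr$. Then $v\mapsto\iota^*(i_v\phi)$ identifies the normal bundle with a positive subbundle of $\Lambda^2T^*M$. We give $M$ the metric which has the induced volume form and for which this subbundle is $\Lambda^2_+$. If $\iota$ is coassociative, this is the induced metric~\cite{McL}. A small self-dual form $\omega$ has a \emph{graph} $J_\omega\colon M\to Y$, defined by the normal exponential map. Put
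\[ F(\omega)\coloneqq J_\omega^*\phi,\qquad H(\omega)\coloneqq\int_0^1J_{t\omega}^*(i_{\partial_tJ_{t\omega}}\phi)\,\dd t\eqqcolon\omega+\cN(\omega). \]
Since $\phi$ is closed,
\begin{equation}\label{eq:FH}
F(\omega)=F(0)+\dd H(\omega).
\end{equation}
Thus both $\cN(\omega)$ and $\dd\cN(\omega)$ are smooth functions of the $1$-jet of $\omega$ that vanish to second order at zero. Moreover, $\cN(\omega)$ vanishes wherever $\omega$ does.

\begin{lemma}\label{lem:L2}
On a closed oriented Riemannian $4$-manifold with $b_2=0$, every $2$-form $\vartheta\in L^2$ determines a unique exact form $\dd\alpha$ such that $\dd\alpha-\vartheta$ is self-dual. It satisfies $\|\dd\alpha\|_{L^2}=\sqrt2\,\|\vartheta^-\|_{L^2}$.
\end{lemma}
\begin{proof}
Hodge theory solves $\dd^-\alpha=\vartheta^-$, and Stokes' theorem gives $\|\dd^+\alpha\|=\|\dd^-\alpha\|$.
\end{proof}

We fix a H\"older exponent and also denote it by $\alpha$. Self-dual forms obey the interior estimate $\|\omega\|_{C^{1,\alpha}}\le C(\|\dd\omega\|_{C^{0,\alpha}}+\|\omega\|_{L^2})$.

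\subsection{Lawlor necks}

Two transverse coassociative planes $\xi_1,\xi_2$ meet in a line. On each of them use coordinates $(s,x)\in\R\times\R^3$ with $s$ along this line, and orient $\R^3$ as the normal space of the other plane. Let $\Omega$ be the radial pull-back to $\R^3\setminus0$ of the area form of $S^2$ with total area one.

\begin{lemma}\label{lem:lawlor}
There is a submanifold $L\cong S^2\times\R$ of $(\xi_1\cap\xi_2)^\perp$, depending smoothly on $(\xi_1,\xi_2)$, such that $\R\times L$ is coassociative and its two ends are graphs over $\xi_1$ and $\xi_2$ of forms
\[ \pm(\Omega+*\Omega)+O(|x|^{-3}), \]
with the corresponding decay of derivatives. The sign is the same for both ends and all pairs. If the three non-zero angles between the planes are at least $1/P$, where $P\ge2$, then the geometry of $L$, the constants in these asymptotics, and their derivatives with respect to $(\xi_1,\xi_2)$ are bounded by powers of $P$.
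\end{lemma}
\begin{proof}
The planes are products of the common line with special Lagrangian planes in $\C^3$. For exactly one orientation of the line, the characteristic angles $\psi_j\in(0,\pi)$ of the latter sum to $\pi$. In particular, the space of ordered transverse pairs is connected. For $a_1,a_2,a_3>0$ put $\Xi(u)\coloneqq u^{-2}(\prod_j(1+a_ju^2)-1)$ and
\[ \psi_j(y)\coloneqq\int_{-\infty}^y\frac{a_j\,\dd u}{(1+a_ju^2)\sqrt{\Xi(u)}},\qquad L\coloneqq\Big\{\big(e^{i\psi_j(y)}(a_j^{-1}+y^2)^{1/2}x_j\big)_j : y\in\R,\ x\in S^2\Big\}. \]
Lawlor~\cite{Law} (see also~\cite{IJS}) showed that $L$ is special Lagrangian, and that $a\mapsto(\psi_j(\infty))_j$ is a bijection from positive triples up to scale onto the triples of angles with sum $\pi$. Each end is the graph of $\dd(c/|x|+O(|x|^{-2}))$. By Stokes' theorem, $4\pi|c|$ is the absolute flux of $\phi$ through the solid ellipsoid bounded by the waist $y=0$, which is the volume of this ellipsoid. We scale this to be one. The sign is constant by connectedness.

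For the bounds, normalise $\max a_j=1$ instead. Then $\Xi\ge1$, so $\psi_j\le\pi\sqrt{a_j}$. Regard $a\mapsto\psi$ as an equivariant map of symmetric matrices. In diagonal directions its derivative $(\partial\psi_j/\partial\log a_i)$ kills constants and has negative off-diagonal entries. In the other directions its eigenvalues are
\[ \frac{\psi_i-\psi_j}{a_i-a_j}=\int_\R\frac{\dd u}{(1+a_iu^2)(1+a_ju^2)\sqrt{\Xi(u)}}. \]
These entries and eigenvalues are bounded away from zero by a power of $\min a_j$. So the inverse map is smooth with polynomial bounds, and the rest follows from the formula for $L$.
\end{proof}

\subsection{Bounded geometry}

The objects in Section~\ref{sec:approx} depend on a parameter $\eps\to0$, and \emph{bounded} means uniformly in $\eps$. A Riemannian manifold, possibly with boundary, is bounded if it has uniformly bounded geometry to all orders. A map or homotopy is bounded if its derivatives are bounded and the preimages of unit balls have bounded volume. A smooth tensor is $O(\eps)$ if each of its $C^m$-norms is. A current is bounded, or $O(\eps)$, if its mass in unit balls is.

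Bounded manifolds have bounded triangulations. Whitney forms, the deformation theorem and de Rham's smoothing pass between forms, simplicial chains and currents by local chain homotopies, which preserve these bounds.

\begin{remark}\label{rem:uniform}
We make standard constructions of differential topology bounded in the following way. The construction is divided into boundedly many rounds, indexed by dimensions of simplices or by a colouring of a cover by balls. In each round one solves independent problems on regions of bounded size: extending a map over a cell, making it transverse, embedding an attaching sphere, or extending an immersion. The data, including formal solutions and the inverses of maps required to be invertible, are bounded. By Arzel\`a--Ascoli they lie in a compact family of solvable problems. All conditions are open, so a solution of one problem can be perturbed to solve all nearby ones. Finitely many solutions therefore suffice up to small perturbation, and the outcome is bounded.
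\end{remark}

\section{Constructing approximate solutions}\label{sec:approx}

Fix a closed strictly positive form $\tau$ with rational class, and $f$ as in Definition~\ref{def:positive}. Set $k\coloneqq\eps^{-10}$. Until the end of Section~\ref{sec:perturb} we replace $\phi$ by $k^3\phi$, which multiplies lengths by $k$.

\subsection{The bundle of local models}

By Bertini's theorem there is a smooth surface $B$ in an abelian threefold whose second fundamental form is non-degenerate somewhere. Let $\tilde B\subset\C^3\subset\R^7$ be its preimage. For $x$ in a non-empty open set $U\subset B$, the germ $\tilde B-x$ is, up to $\mathrm{SU}(3)$, the graph
\begin{equation}\label{eq:quadric}
z_3=\tfrac12q(z_1,z_2)+O(|z|^3),\qquad q=\lambda_1z_1^2+\lambda_2z_2^2,
\end{equation}
where $\lambda_1,\lambda_2>0$ are bounded away from zero.

Let $E$ be the tautological bundle over the Grassmannian of oriented $4$-planes in $\R^N$, with $N$ large, and let $\nu$ be a stable normal bundle of this Grassmannian. Let $Q$ be the sphere bundle of $E\oplus\nu\oplus\R^N$ and pull $E$ back to $Q$. The oriented frame bundle of $E$ is $5$-connected, and $TQ$ is stably isomorphic to $E$. A generic lift of the classifying map of $TB$ therefore embeds $B$ with trivial normal bundle. So $Q$ contains an open set $B\times\R^n$ over which $E=TB$. Choose a smooth $t\colon Q\to[0,1]$ with compact support in this set, depending only on the $\R^n$-coordinate, and equal to $1$ and to $t_0$ on non-empty open sets. The small constant $t_0>0$ depends only on $U$ and is fixed in Lemma~\ref{lem:cluster}.

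Let $\pi\colon Z\to Y$ be the bundle of oriented isometries $j$ from a fibre of $E$ onto a coassociative plane in $TY$, and write $\dim Z=d+4$. Its fibre $Z_0$ is a bundle over $\Gr$ with $5$-connected fibres. Thus
\begin{equation}\label{eq:fibre}
H_i(Z_0,\R)=0\quad(i=1,2,3),\qquad H_4(Z_0,\R)=\R.
\end{equation}
Let $\cF\to Y$ be the bundle of $\Gt$-frames. If $E$ is realised over an open set $O\subset Q$ as a field of coassociative planes in $\R^7$, then each $j$ extends uniquely to a frame, and the part of $Z$ over $O$ is $\cF\times O$. This applies to $O=B\times\R^n$.

The \emph{model} of a point $(p,x,z)\in\cF\times B\times\R^n$ with $t>0$ is the germ $t^{-1}p(\tilde B-x)$ in the tangent space of $Y$. Where $t=0$, the model is the image of $j$. Models are coassociative and vary smoothly over $Z$.

Fix a $\Gt$-connection on $Y$. Together with an invariant metric on $Z_0$ it defines a metric $h$ on $Z$. Define an oriented $4$-plane field $D\subset TZ$ as follows. Over $B\times\R^n$ it consists of the vectors which move $p$ horizontally with velocity $p(v)$ and move $x$ with velocity $tv$, for $v\in T_xB$. Where $t=0$, it is the horizontal lift of the image of $j$. The pull-back of $\phi$ to $Z$, again denoted by $\phi$, vanishes on $D$.

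If $Y$ is replaced by $\R^7$, then $D$ is integrable and the leaf through a point projects onto its model. Over balls of bounded radius the actual structure differs from this flat one by $O(1/k)$. Let $h_\eps$ be obtained from $h$ by stretching $D^\perp$ by $1/\eps$. Cover $Z$ by foliation charts of the flat structure, of fixed $h$-size and bounded overlap, and stretch their transverse coordinates by $1/\eps$. In the resulting coordinates $(x,y)\in\R^4\times\R^d$, the metric $h_\eps$ is bounded and $D=\R^4+O(\eps)$. From now on $Z$ carries $h_\eps$ unless stated otherwise. Since $\phi|_D=0$, we have
\begin{equation}\label{eq:phismall}
\phi=O(\eps)\quad\text{on }Z.
\end{equation}
We identify smooth currents with multivector fields and write $(T\hook\phi)(\alpha)\coloneqq T(\phi\wedge\alpha)$.

\begin{proposition}\label{prop:cycle}
There is a smooth closed $4$-current $T$ on $Z$ with integral class such that
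\begin{enumerate}
\item $T=f_\eps D+O(\eps)$, where $f_\eps>0$ and $1/f_\eps$ are bounded;
\item $\pi_*T=m_0\tau$ for an integer $m_0$ comparable to $k^3\eps^{-d}$;
\item $T\hook\phi$ is the boundary of a $2$-current of size $O(\eps)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first work with $h$. Choose a smooth positive probability density on $Q$ that is a product near the support of $t$, with the Riemannian volume on $B$. Together with Haar measure and the volume of $Y$ it gives a volume form on $Z$. Put $\tilde f\coloneqq c+\kappa\cdot(f-c)$, where $0<c<\min f$, and $\kappa\ge0$ is a function on $Q$ of integral one whose support is disjoint from that of $t$. Let $T_0\coloneqq\tilde fD$, with $D$ normalised to project to a unit $4$-vector. Then $\pi_*T_0=k^3\tau$ and $T_0\hook\phi=0$.

In the flat structure, with the dependence of $f$ on $Y$ frozen, $T_0$ is closed. Indeed, it is a translation invariant superposition of complete planes and of copies of $t^{-1}p(\tilde B)$. Hence $\partial T_0=O(1/k)$, and $\pi_*\partial T_0=0$ because $\tau$ is closed.

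We claim that a smooth cycle $e=O(1/k)$ of dimension at most three with $\pi_*e=0$ is the boundary of some $S=O(1/k)$ with $\pi_*S=0$. Decompose $e$ by horizontal degree. The component of highest horizontal degree is a fibrewise cycle. It is a fibrewise boundary, by~\eqref{eq:fibre} if its vertical degree is positive and by $\pi_*e=0$ otherwise. The Green operator of $Z_0$ gives a primitive of size $O(1/k)$, which has positive vertical degree and so pushes forward to zero. Subtracting its boundary lowers the horizontal degree. The claim follows by induction.

Apply the claim to $\partial T_0$ to obtain $S$, and then to the $1$-cycle $(T_0-S)\hook\phi=-S\hook\phi$. By~\eqref{eq:fibre}, there is an integral class $a$ on $Z$ with $\pi_*a=n_0[\tau]$ for some integer $n_0>0$, and the kernel of $\pi_*$ on $H_4(Z,\R)$ comes from $Z_0$. Choose $\lambda\in[\eps^{-d},2\eps^{-d}]$ with $m_0\coloneqq\lambda k^3\in n_0\mathbb{Z}$. The class of $\lambda(T_0-S)$ differs from $(m_0/n_0)a$ by a real multiple of an integral class of $Z_0$. Represent the latter by an invariant cycle in $Z_0$, averaged over all fibres. Adding a multiple of this cycle with coefficient in $[0,1]$ makes the class integral, and affects neither (2) nor (3). The result is $T$. Passing to $h_\eps$ absorbs the factor $\lambda$ and costs at most $\eps^{-4}$ in the norms of multivectors.
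\end{proof}

\subsection{Realising the cycle by a branched manifold}

\begin{definition}
A \emph{sheet} is a bounded map $u$ from a bounded oriented $4$-manifold to $Z$ for which the $D$-component of $\dd u$ is an orientation preserving isomorphism with bounded inverse.
\end{definition}

In the charts a sheet is locally a graph $y=y(x)$ with bounded derivatives. Hence, near each point, $\pi\circ u$ is $O(\eps)$-close to the model of the image of that point.

\begin{proposition}\label{prop:branched}
For small $\eps$ there are a closed oriented bounded $4$-manifold $X$, a bounded map $u\colon X\to Z$, and a $2$-form $\beta=O(\eps)$ with $u^*\phi=\dd\beta$ such that:
\begin{enumerate}
\item $X$ contains disjoint bounded copies of $T^2\times D^2$ on which $(u,\beta)$ is pulled back from a sheet by $(s,z)\mapsto(s,z^2)$. Away from the tori $T^2\times0$, the map $u$ is a sheet.
\item Every point of $Z$ has $h$-distance $O(\eps)$ from the image of a point of $X$ whose distance to the tori is bounded below.
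\item $u_*X-mT$ is the boundary of a bounded current, for a bounded integer $m>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use Remark~\ref{rem:uniform} throughout. By~\eqref{eq:phismall}, a bounded homotopy of $u$ changes a primitive of $u^*\phi$ by $O(\eps)$.

\smallskip\noindent\textbf{Step 1: a framed representative.}
Let $K$ be a bounded triangulation of $Z$. Integrating the form dual to $T$ gives a bounded real $d$-cocycle. It is the sum of an integral cocycle and the coboundary of a real cochain. Replacing this cochain by its fractional part makes both summands bounded.

Let $S^{D^\perp\oplus\R}$ be the fibrewise one-point compactification, and consider the bundle of its based loop spaces. The fibre $\Omega S^{d+1}$ is $(d-1)$-connected, so the integral cocycle defines a section over the $(d+1)$-skeleton. The three remaining obstructions lie in the first three stable stems, which are killed by $24$. Pointwise concatenation of loops multiplies obstructions. Thus $m=24^3$ times the cocycle comes from a global section.

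Regard it as a section of $S^{D^\perp\oplus\R}$ over $Z\times[0,1]$, and make it transverse to zero. Its zero set is a closed bounded $4$-manifold $N$ with a bounded map $u\colon N\to Z$ and a stable isomorphism $TN\cong u^*D$. Moreover,
\begin{equation}\label{eq:homologous}
u_*N-mT=\partial(\text{bounded current}).
\end{equation}

\smallskip\noindent\textbf{Step 2: making $u^*\phi$ exact.}
Triangulate $N$ and homotope $u$ to map vertices and edges to vertices and edge paths of $K$. Attach the mapping cylinder of $N^{(1)}\to K^{(2)}$ to $N$. Thicken its cells to handles of index at most two attached to $N\times[0,1]$, with framings chosen so that the stable isomorphism extends. This gives a bounded bordism $\hat N\to Z$ from $N$ to a manifold $N'$, which again satisfies~\eqref{eq:homologous}.

The $1$-cycle $e\coloneqq N'\hook u^*\phi$ is $O(\eps)$. In $\hat N$ it is homologous to a cycle $e'$ in $K^{(1)}$ through a chain of size $O(\eps)$. By~\eqref{eq:phismall}, \eqref{eq:homologous} and Proposition~\ref{prop:cycle}(3), $u_*e$ bounds a chain of size $O(\eps)$ in $Z$. Hence $e'$ bounds such a chain in $K^{(2)}$, and $e$ bounds one in $\hat N$. Now $\hat N$ arises from $N'$ by attaching handles of index at least three, so this $2$-chain can be pushed into $N'$. After smoothing, this says that $u^*\phi=\dd\beta$ on $N'$ with $\beta=O(\eps)$. We rename $N'$ as $N$.

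\smallskip\noindent\textbf{Step 3: folds.}
The stable isomorphism reduces to $TN\oplus\R\cong u^*D\oplus\R$, and over the $3$-skeleton to $TN\cong u^*D$. We use the Smale--Hirsch theorem in its relative, $C^0$-dense form~\cite{EM}: formal immersions can be deformed to immersions in positive codimension, and also in codimension zero near a polyhedron of positive codimension. Applied to $x\circ u$, simplex by simplex, it makes a neighbourhood of the $3$-skeleton a sheet. On each remaining ball $\Delta$ it extends $x\circ u$ from the boundary collar to an immersion $(x,\eta)\colon\Delta\to\R^4\times\R$. We may take $\eta$ to be zero on $\partial\Delta$, positive inside, and Morse with distinct critical values.

The regular levels of $\eta$ are immersed oriented hypersurfaces in $\R^4$. Two $C^1$-close hypersurfaces are joined by immersed collars to a common parallel hypersurface. So a regular homotopy of levels can be replaced by a finite zigzag of immersed collars. Near a critical point of $\eta$, the map $x$ is itself an immersion. Near the rest of the critical level $\{\eta=c\}$, add to $x$ the unit normal of the level multiplied by $\pm C(\eta-c)$. For large $C$, and the sign dictated by the Jacobian at the critical point, this immerses a thin slab around the level and moves its boundary only slightly.

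Stacking these pieces, we have homotoped $u$ so that $N=N_+\cup(-N_-)$ for two sheets $N_\pm$ with common boundary. We arrange that $u$ agrees on their boundary collars. The forms $\beta$ on the two collars then differ by the differential of a form of size $O(\eps)$, so we can make them agree too. Extend $N_-$ slightly beyond its boundary.

\smallskip\noindent\textbf{Step 4: finding room for $N_-$ inside $N_+$.}
We construct a handle decomposition of $N_-$, and disjoint embeddings of ball neighbourhoods of the handles into the interior of $N_+$ that preserve $u$ and $\beta$. Lengths and volumes on sheets are here measured in $Y$.

Over each $x$, the signed number of points of $N$ with $y$ in a cube of large side $\Lambda$ is at least $c\Lambda^d$. To see this, weight the points by a cut-off function $\kappa(y)$ of the cube. Evaluate~\eqref{eq:homologous} on $\kappa(y)\psi(x)\,\dd x$, where $\psi$ is a fixed bump function. This shows that the average weighted count is at least $2c\Lambda^d-O(\Lambda^{d-1})$. The count varies with $x$ by $O(\Lambda^{d-1})$.

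Let $\delta\ll1\ll\Lambda\ll\Lambda'$. A \emph{window} is the product of an $x$-ball of fixed small radius and a $y$-cube of side $\Lambda'$. The \emph{density} of a subset of $N$ is its volume over a window, divided by $\Lambda'^d$. Tile each chart by \emph{boxes}, which are products of an $x$-cube of side $\delta$ and a $y$-cube of side $\Lambda$. Discard those that leave the chart or meet an earlier chart. The part of $N$ outside the boxes has density $O(\delta+\Lambda/\Lambda')$.

Call a component of $N_\pm$ over a box \emph{complete} if it is a graph over the whole $x$-cube. The other components lie near $\partial N_\pm$ or near the boundary of the $y$-cube, so they have density $O(\delta+1/\Lambda)$. In each box, match as many complete components of $N_-$ as possible with complete components of $N_+$. By the signed count, the unmatched complete components of $N_-$ have no more volume than the incomplete components of $N$. Shrink the matched components of $N_-$ slightly to smooth balls, which will be $0$-handles, and let $N_-^0$ be their complement. Let $N_+^0$ be the complement of the matched components in $N_+$. For any $\eta>0$ we can thus arrange that, in every window, $N^0_-$ has density at most $\eta$ and $N_+^0$ has density at least $c'$. Here $c'>0$ is independent of $\eta$.

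Next we make these bounds pointwise. Take boundedly many bounded vector fields that span $D$, and let $\Phi_a$ be the time-one flow of their linear combination with small coefficient vector $a$. The map $\Phi_a$ changes $y$ by $O(\eps)$, and its $x$-coordinate depends submersively on $a$. Replace $N$ by the disjoint union of the copies $\Phi_a\circ u$, where $a$ runs through a fine grid of $n_1$ points. This multiplies $m$ by $n_1$. By averaging, over every $x$ and every $y$-cube of side $\Lambda'$ there are now at most $C\eta n_1\Lambda'^d$ points of a small neighbourhood of $N_-^0$. There are at least $c''n_1\Lambda'^d$ points of $N_+^0$ at a definite distance from its boundary. The constants $C,c''>0$ are independent of $\eta$.

Complete the $0$-handles to a handle decomposition of $N_-$, enlarged by a thin collar, using handles of diameter at most $\delta'$. For $\delta'$ small compared with all previous scales, a fine triangulation does this so that each $\delta'$-ball meets a universally bounded number of handles. To each small handle in turn, assign a ball of radius $O(\delta')$ in $N_+^0$ with the same $x$-coordinates, at transverse distance $O(\Lambda')$. There are at least $c''n_1\Lambda'^d$ candidates, and earlier choices block at most $C'\eta n_1\Lambda'^d$ of them. For small $\eta$ this succeeds, and an unused ball remains at every location. These unused balls will give~(2).

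Finally, interpolate linearly in the chart, inside each assigned ball and each matched component of $N_+$, until $u$ agrees with the map on the corresponding neighbourhood in $N_-$. Since $x$ changes only by $O(\eps)$, $N_+$ remains a sheet. By the Poincar\'e lemma we can make the forms $\beta$ agree as well.

\smallskip\noindent\textbf{Step 5: merging holes.}
We say that a manifold has a \emph{hole} $V$, where $V$ is a domain in the extension of $N_-$, if a collar of part of its boundary is identified with an outer collar of $\partial V$, preserving $u$ and $\beta$. Removing the copy of a handle from $N_+$ produces a hole.

Suppose that there are two holes $V_1,V_2$ whose boundaries meet transversely in a surface $\Sigma$. Near $\Sigma$ use coordinates $\Sigma\times\R^2$ with $V_i=\{\zeta_i\ge0\}$. Add thin inner collars, so that the manifold contains separate copies of $\{\zeta_1\le c\}$ and $\{\zeta_2\le c\}$. Cut both copies along $\{0\le\zeta_1=\zeta_2\le c\}$ and reglue them crosswise. The result is doubly branched along $\Sigma$, which has trivial normal bundle. After rounding corners, its holes are slightly shrunken copies of $V_1\cup V_2$ and $V_1\cap V_2$. Fill the second hole with a copy of that domain.

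We merge the handles in this way in the order of their index, letting each overlap its predecessors slightly. For index $i$ we have $\Sigma=S^{i-1}\times S^{3-i}$, which is empty, a torus, or a pair of spheres. A sphere is turned into a torus by adding to the new handle $V_2$ a thin tube around a short arc in $\partial V_1$ with both ends on that sphere. This changes $V_1\cup V_2$ only by an isotopy.

After five rounds, and after filling in a collar, the hole is exactly $N_-$. The original boundary collar of $N_+$ lies on the inner side of $\partial N_-$, so it can be glued to this hole. We obtain a closed manifold $X$ that satisfies (1) and $u_*X=u_*N_+-u_*N_-$. Hence (3) follows from~\eqref{eq:homologous}.
\end{proof}

\subsection{Resolving the branch tori}

Write $\eps=\theta^2$ and $\theta=\sigma^a$ with $a$ large. From now on, estimates involve a fixed large number of derivatives.

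\begin{proposition}\label{prop:immersed}
For every $\kappa>0$ and small $\sigma$, the map $\pi\circ u$ can be modified near the tori to an immersion $\iota\colon X\to Y$ with $\iota^*\phi=\dd\beta_0$. Let $\rho$ denote the distance from the tori, measured in the underlying sheets. Then, with $C$ independent of $a$ and $\kappa$:
\begin{enumerate}
\item The components of $\{\rho\le6\sigma\}$ are copies of $T^2\times D^2$. There the geometry of $\iota$ is bounded by $\theta^{-C}$, and $\beta_0=O(\theta^{-C}\sigma^\kappa)$.
\item On $\{\rho\ge\sigma/2\}$, the map $\iota$ is a graph over $\pi\circ u$ of size $O(\theta\sigma^{-C})$, and $\beta_0=O(\theta\sigma^{-C})$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the sheet underlying a torus take Fermi coordinates $(s,\zeta)\in T^2\times\C$. Let $e^1,e^2$ be a global orthonormal coframe of $T^2$ and put $e\coloneqq e^1+ie^2$. Choose a frame $\omega_1,\Re\Psi,\operatorname{Im}\Psi$ of $\Lambda^2_+$ with $\omega_1=e^1\wedge e^2+\frac i2\dd\zeta\wedge\dd\bar\zeta$ and $\Psi=e\wedge\dd\zeta$ along $\zeta=0$. In fibre coordinates $(b,z)\in\R\times\C$ the tautological $2$-form is $\lambda=b\,\omega_1+\Re(z\Psi)$. Pull $\phi$ back to $\Lambda^2_+$ by the exponential map, with the fibres scaled by $\theta$. Since $\beta=O(\theta^2)$, the radial homotopy formula gives a primitive $\theta(\lambda+\theta\lambda')$ that extends $\beta$, with $\lambda'$ bounded.

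We construct an immersion $g(s,z)=(s,\zeta(s,z);b(s,z),z)$ into $\Lambda^2_+$ for which
\[ G\coloneqq g^*\dd(\lambda+\theta\lambda')\qquad\text{and}\qquad g^*(\lambda+\theta\lambda')|_{z=0} \]
vanish to high order. Keep $\lambda'$ fixed, treat $\theta$ as a variable, and grade Taylor coefficients by $\deg z=\deg\bar z=1$ and $\deg\theta=2$. For $\zeta=z^2$ and $b=0$, the coefficients of $G$ have degree at least two. Suppose that they have degree at least $j\ge2$. Adding terms $\zeta',b'$ of degree $j+1$ changes $G$, modulo higher degrees, by
\[ \dd_zb'\wedge e^1\wedge e^2+\Re(\partial_{\bar z}\zeta'\,\dd z\wedge e\wedge\dd\bar z). \]
The second term can cancel any component containing $\dd z\wedge\dd\bar z$. The remaining component of degree $j$ is $\dd_z$-closed, because $\dd G=0$, so the first term can cancel it. The $z$-independent part of $b$ is still free in each degree, starting with degree two. It changes $g^*(\lambda+\theta\lambda')|_{z=0}$ by $b\,e^1\wedge e^2$ to leading order, and we use it to kill this restriction.

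Stop at a degree larger than $2\kappa$ plus the number of derivatives used. By the radial homotopy formula in $z$, the form $g^*(\lambda+\theta\lambda')$ is the differential of a bounded $1$-form, plus an error which is $O(\sigma^\kappa)$ where $|z|^2=O(\sigma)$. We have $\zeta=z^2+O(|z|^3+\theta)$. For $\sigma/4\le|z|^2\le c$, with $c$ small and fixed, the image of $g$ is therefore the graph of a section over the double cover. Cut off this section and the $1$-form where $|z|^2$ is comparable to $c$. Subtracting $\theta$ times the differential of the cut-off $1$-form from the primitive gives $\beta_0$. In the coordinates $(s,z)$, the resulting map to $Y$ has bounded derivatives and singular values at least $c'\theta$. The estimates follow.
\end{proof}

\section{Perturbing to a coassociative submanifold}\label{sec:perturb}

We use the parameters
\begin{equation}\label{eq:parameters}
\ell=\sigma^3,\quad R=\sigma^{a_1},\quad \mu=\sigma^{a_2},\quad W_+=\sigma^{a_3},\quad\theta=W_+^2,\quad W_-=\sigma^{a_4}.
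\end{equation}
The exponents $a_1\ll a_2\ll a_3\ll a_4\ll\kappa$ are chosen in this order, and then $\sigma\to0$. Exponents denoted by $C$ never depend on $a_3$, $a_4$ or $\kappa$.

\subsection{Necks as sources}

Let $A_1,A_2$ be $4$-dimensional submanifolds that meet transversely along a circle $\gamma$. Let $P\ge2$ bound the geometry of $Y$, $A_i$ and $\gamma$, the length of $\gamma$, and the reciprocals of its tubular radius and of the angles of intersection. Take Fermi coordinates $(s,x)$ around $\gamma$ in $A_i$. Let $\chi$ be a fixed cut-off function of $|x|/R$, equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$. With the sign of Lemma~\ref{lem:lawlor}, put
\[ \Theta_i\coloneqq\pm\dd\chi\wedge\Omega\in\Omega^3(A_i). \]
Up to a universal sign, this is a Thom form of $\gamma$ in $A_i$, cooriented by the other submanifold. We call $\{R\le|x|\le3R\}$ the \emph{shell}.

\begin{proposition}\label{prop:neck}
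There are universal constants $C\ll a$ with the following property. Let $R\le P^{-a}$ and $\delta\le R^a$, and suppose that $\phi|_{A_i}$ and its derivatives are at most $\delta$. Let $0\le w\le\delta$, and let $\omega_i$ be self-dual forms on $A_i$ with $\|\omega_i\|_{C^{1,\alpha}}\le\delta$ and $F(\omega_i)=0$ on $\{|x|<R\}$. Then there are $2$-forms $\eta_i$, supported in the shells, such that:
\begin{enumerate}
\item $\|\eta_i\|_{L^2}\le P^CR^{1/2}w$ and $\|\dd\eta_i\|_{C^{0,\alpha}}\le R^{-a}w$.
\item If $w>0$, the graphs of $\omega_1$ and $\omega_2$ over $\{|x|\le3R\}$ can be replaced by a $C^{1,\alpha}$-immersed copy of $S^1\times S^2\times[0,1]$ in a neighbourhood of $\gamma$. It is a graph over each shell, where $\phi$ pulls back to $F(\omega_i)+w\Theta_i+\dd\eta_i$. Between the shells it is coassociative.
\item $\eta_i$ depends continuously on $(\omega_1,\omega_2,w)$, from the $C^1$-topology to the weak $L^2$-topology.
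\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{sec:neck}. The \emph{weight} $w$ cannot be negative, and a neck always acts on two pieces. The next lemma overcomes both restrictions. We identify $2$-vectors with $2$-forms, and integrate sections of $\Lambda^2_-$ over small balls using a smooth trivialisation.

\begin{lemma}\label{lem:cluster}
Let $A_0\subset\R^7$ be a model, regarded as a complex surface in some $n^\perp$. Let $\Pi\subset T_0A_0$ be a complex line and $x_1,x_2,x_3\in U$. There are $g_i\in\Gt$ and $v_i=O(\ell^2)$ such that $A_0$ and
\[ A_1=v_1+g_1(\tilde B-x_1),\quad A_2=v_2+g_2(\tilde B-x_2),\quad A_3=v_3+t_0^{-1}g_3(\tilde B-x_3) \]
have distinct tangent planes and the following properties.
\begin{enumerate}
\item The pairs $01$, $12$, $13$ and $23$ meet transversely along disjoint circles in a ball of radius $O(\ell)$, with $P=\ell^{-C}$.
\item There are positive weights $w=O(\ell^{-2})$ for the circles, and $2$-forms $b_i$ on $A_i$ supported in that ball, such that $\dd b_i$ is the sum of the forms $w\Theta$ on $A_i$. They satisfy $\|b_i\|_{L^1}=O(1)$, $\|b_i\|_{C^2}\le R^{-C}$ and, with a universal sign,
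\[ \int b_0^-=\pm\Pi^-+O(\ell),\qquad\int b_i^-=O(\ell)\quad(i=1,2,3). \]
\end{enumerate}
In a $\Gt$-frame adapted to $(n,\Pi,T_0A_0)$, the vector $v_i$ is fixed and $g_i$ depends only on $x_i$. The conclusions persist under perturbations of size $O(\theta\sigma^{-C})$.
\end{lemma}
\begin{proof}
Consider first two coassociative germs $A,A'$ at the origin whose tangent planes meet exactly in an oriented $2$-plane $L$. Let $h_A$ be the $n(L)$-component of the second fundamental form of $A$, restricted to $L$. Assume $h_A<h_{A'}$, and displace $A$ by $c\ell^2n(L)$ with $c>0$. The projections of the germs to $n(L)^\perp$ meet transversely in a surface tangent to $L$. On this surface the difference of their heights is
\[ c\ell^2-\tfrac12(h_{A'}-h_A)(z)+O(|z|^3). \]
So they meet, at angles at least $c'\ell$, along a circle which is an ellipse of size $\ell$ up to relative error $O(\ell)$.

Up to a universal sign, the Thom class of $A'$ is the differential of the current given by the part of the cylinder over $A'$ that lies above $A'$. On $A$ this current restricts to the disc inside the circle, with the complex orientation. On $A'$ the analogous current restricts to the outside of the circle, so the compactly supported primitive is minus the disc. Smoothing these discs at scale $R$ gives primitives of the forms $\Theta$. We say that $A$ \emph{receives} $L$ and $A'$ receives $-L$. Up to a universal sign and relative error $O(\ell)$, the integral of the anti-self-dual part of each primitive is the area of the disc times the anti-self-dual part of the plane received.

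For the germ~\eqref{eq:quadric}, consider the planes $\Pi_\varphi\coloneqq e^{i\varphi}e_1\wedge e^{i\varphi}e_2$. They all have the same anti-self-dual part, and
\[ n(\Pi_\varphi)=e^{-2i\varphi}e_3,\qquad h(e^{i\varphi}x)=\cos(4\varphi)\,q(x)\quad(x\in\R^2). \]
Choose $g_1$ so that $\Pi_0$ becomes $\Pi$ and $T_0A_0\cap T_0A_1=\Pi$. On $\Pi$ we have $h_{A_0}=0<h_{A_1}$. In $T_0A_1$ put $L_1\coloneqq\Pi_{\pi/4}$ and $L_2\coloneqq-\Pi_{3\pi/4}$. These are orthogonal complex lines for the same vector $n'\coloneqq n(L_1)=n(L_2)$, and $h_{A_1}$ is negative on $L_1$ and positive on $L_2$. Let $L_3$ be the third orthogonal complex line in $n'^\perp$.

Choose $g_2$ so that $A_2$ is a complex surface in $n'^\perp$ tangent to $L_1\oplus L_3$. Then $h_{A_2}=0$. Choose $g_3$ so that $A_3$ is tangent to $L_2\oplus L_3$ and its own plane $\Pi_{\pi/4}$ is $L_3$. Then $h_{A_3}<0$ on $L_3$. For small $t_0$ we also have $h_{A_3}<h_{A_1}$ on $L_2$. Finally put
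\[ v_1=-\ell^2n,\qquad v_2=v_1-\ell^2n',\qquad v_3=v_1+\ell^2n'. \]
By the first paragraph we obtain four circles around the origin, near $\Pi$, $L_1$, $L_2$ and $L_3$. These planes meet pairwise only in $0$, so the circles are disjoint. Choose the weights so that weight times area is $1$ for the first circle and $\frac12$ for the others. Then $A_0,\dots,A_3$ receive in total
\[ \Pi,\qquad-\Pi_0+\tfrac12(\Pi_{\pi/4}+\Pi_{3\pi/4}),\qquad-\tfrac12(L_1+L_3),\qquad\tfrac12(L_2+L_3). \]
The last three are self-dual in the respective tangent planes.
\end{proof}

A \emph{cluster} consists of four small balls in $X$ whose images are in this position. Its forms $b_i$ add up to a form $b$ on $X$. Partition $\{\rho\ge\sigma\}$ into \emph{cells} of diameter $O(\sigma^2)$, each of which contains a ball of radius $c\sigma^2$.

\begin{lemma}\label{lem:placement}
One can attach six clusters to every cell such that:
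\begin{enumerate}
\item Their pieces $A_0$ lie in the cell, and their vectors $\Pi^-$ are, up to $O(\sigma^2)$, the elements of an orthogonal basis of $\Lambda^2_-$ and their negatives.
\item On their other pieces $\rho$ is bounded below independently of $\sigma$.
\item The centres of all pieces of all clusters have mutual distance at least $c'\sigma^2$ in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The anti-self-dual parts of the complex lines in $\C^2$ fill a sphere. Cover $Q$ by finitely many sets $O$, with Lebesgue number bounded below, such that over $O$ we have $Z=\cF\times O$ and can choose six lines as in (1) smoothly. Their adapted frames have the form $(p,q)\mapsto p\,g(q)$ for smooth maps $g\colon O\to\Gt$.

We choose all clusters independently at random. Pick the centre of $A_0$ uniformly in a ball of radius $c\sigma^2/2$ in the cell. For $i=1,2,3$ pick $x_i\in U$ uniformly, and pick a point of $\R^n$ uniformly in an open set where $t$ has the required value. Lemma~\ref{lem:cluster} then specifies three points of $Z$. Proposition~\ref{prop:branched}(2) provides pieces of $X$ that realise their models up to $O(\theta\sigma^{-C})$.

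Consider balls of radius $\eps$ for the metric $h$. The preimage in $X$ of such a ball has volume $O(\eps^4)$, measured in $Y$. So it contains an expected number $O(\eps^4\sigma^{-8})$ of centres of pieces $A_0$. The points of $Z$ whose adapted frame lies in a given $\eps$-ball of $\cF$ are covered by $O(\eps^{-\dim Q})$ balls. The independent random point of $Q$ falls into a given $\eps$-ball with probability $O(\eps^{\dim Q})$. Hence the same expected number bounds the specified points of $Z$ in an $\eps$-ball. The $O(\eps)$-neighbourhood of the image of a ball of radius $c'\sigma^2$ in $X$ is covered by $O(c'^4\sigma^8\eps^{-4})$ such balls. So the expected number of centres in that ball is $O(c'^4)$.

The four centres of one cluster are far apart in $X$, since their tangent planes differ. For small $c'$, the probabilities that a given cluster violates (3) with each of the others therefore sum to at most $\frac14$. We conclude as in the proof of the local lemma in~\cite{WW}. Let $p(S)$ be the probability that a set $S$ of clusters satisfies (3). By induction on $|S|$,
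\[ p(S\cup\{v\})\ge p(S)-\tfrac14\max_{v'\in S}p(S\setminus\{v'\})\ge\tfrac12p(S). \]
Thus (3) holds with positive probability.
\end{proof}

\subsection{The linear estimate}

Call the components of $\{\rho<\sigma\}$ \emph{cores}. Define a function $W$ on $X$ by $W=W_-$ for $\rho\le2\sigma$ and $W=W_+$ for $\rho\ge3\sigma$, with $\log W$ affine in $\rho$ in between. On balls of radius $O(\sigma^{3/2})$ it is constant up to a factor $1+o(1)$. Let $\cY$ be the space of $2$-forms with finite norm
\[ \|\vartheta\|\coloneqq\max_V\frac1{W(V)}\Big(\frac{\|\vartheta\|_{L^2(V)}}{\mathrm{vol}(V)^{1/2}}+\mu\,\|\dd\vartheta\|_{C^{0,\alpha}(V')}\Big). \]
Here $V$ runs over all cells and cores, $V'$ is its $\sigma^2$-neighbourhood, and $W(V)\coloneqq\sup_VW$.

\begin{proposition}\label{prop:linear}
To every $\vartheta\in\cY$ one can assign a self-dual form $\omega(\vartheta)$, a coefficient $c(\vartheta)\ge0$ for each cluster, and a form $\cR(\vartheta)\in\cY$, all vanishing for $\vartheta=0$, such that
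\[ \omega(\vartheta)+\vartheta+\sum c(\vartheta)\,b-\cR(\vartheta)\quad\text{is closed}. \]
The map $\cR$ has Lipschitz constant at most $\frac14$. The coefficient of a cluster attached to $V$ has Lipschitz constant $O(\sigma^8W(V))$. As a map to $C^{1,\alpha}(V')$, the form $\omega$ has Lipschitz constant at most $\sigma^{-C}W(V)+\theta^{-C}W_-$.
\end{proposition}
\begin{proof}
For each cell $V$, expand $-\int_V\vartheta^-$ in the basis of Lemma~\ref{lem:placement}(1), taking the sign in Lemma~\ref{lem:cluster} into account. Let the six coefficients be the positive and negative parts of the coordinates. Everything below is linear in $(\vartheta,c)$, so the estimates, which we write for $\|\vartheta\|\le1$, also apply to differences.

Split $\vartheta+\sum c\,b$ into the following terms: for each cell, the restriction of $\vartheta$ plus the six forms $c\,b_0$; each form $c\,b_i$ with $i\ge1$; and the restriction of $\vartheta$ to each core. A term $\psi$ of the first two kinds is supported in a ball of radius $O(\sigma^2)$ and satisfies
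\[ \|\psi\|_{L^1}=O(\sigma^8W),\qquad\int\psi^-=O(\sigma^{10}W), \]
with $W$ evaluated on its support. For the second kind this uses that $W$ is maximal there.

The concentric ball of radius $3\sigma^{3/2}$, rescaled to unit size, is nearly flat. Embed it into a sphere $S^4$ of bounded geometry, and solve $\dd^-\alpha=\psi^-$ with the Green operator. Let $\chi'$ cut off between the radii $\sigma^{3/2}$ and $2\sigma^{3/2}$, and put
\[ \cR_\psi\coloneqq-(\dd\chi'\wedge\alpha)^-,\qquad\omega_\psi\coloneqq\dd(\chi'\alpha)-\psi+\cR_\psi. \]
Then $\omega_\psi$ is self-dual. The Green kernel is smooth off the diagonal, and its Taylor expansion at the centre gives
\[ |\cR_\psi|\le C\sigma^{-6}\Big(\Big|\int\psi^-\Big|+\sigma^{1/2}\|\psi\|_{L^1}\Big)=O(\sigma^{5/2}W). \]
Each derivative costs a factor $\sigma^{-3/2}$. By Lemma~\ref{lem:placement}(3), only $O(\sigma^{-2})$ terms contribute at any point. So the sum of these remainders has norm $O(\sigma^{1/2})$ in $\cY$.

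For a core, embed the surrounding component $T^2\times D^2$ of $\{\rho\le6\sigma\}$ into $S^4$, extend the metric arbitrarily, and apply Lemma~\ref{lem:L2}. On $\{3\sigma\le\rho\le6\sigma\}$ the form $\dd\alpha$ is exact and self-dual. Near $\{4\sigma\le\rho\le5\sigma\}$ it therefore has a smooth primitive of size at most $\theta^{-C}W_-$. Cutting off this primitive there defines $\omega_\psi$ and $\cR_\psi$ as before. The remainder is supported where $W=W_+$, so its norm is small once $a_4\gg a_3$.

Let $\omega$ and $\cR$ be the sums over all terms. Lemma~\ref{lem:L2} bounds $\omega$ locally in $L^2$. Since $\dd\omega=\dd(\cR-\vartheta-\sum c\,b)$, the interior estimate bounds it in $C^{1,\alpha}$.
\end{proof}

\subsection{The existence theorem}

\begin{theorem}\label{thm:main}
Let $Y$ be a closed $7$-manifold with a closed $\Gt$-structure, and let $\tau$ be a closed strictly positive $3$-form with rational class. Then there are closed immersed coassociative submanifolds $M_j$ and positive integers $m_j$ such that $[M_j]$ is Poincar\'e dual to $m_j[\tau]$, and $M_j/m_j\to\tau$ as currents.
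\end{theorem}
\begin{proof}
Let $\mathcal{K}$ be the set of $\eta\in\cY$ with $\|\eta\|\le1$ that are supported in the shells of the clusters. It is convex and weakly compact in $L^2$. For $\eta\in\mathcal{K}$ consider the equation
\begin{equation}\label{eq:fixed}
\vartheta=\cR(\vartheta)+\cN(\omega(\vartheta))+\beta_0+\eta.
\end{equation}
Proposition~\ref{prop:immersed} and~\eqref{eq:parameters} give $\|\beta_0\|\le1$. By Proposition~\ref{prop:linear}, on the ball $\|\vartheta\|\le4$ the quadratic term has Lipschitz constant at most $\sigma^{-C}W_++\theta^{-C}W_-\le\frac14$. So~\eqref{eq:fixed} has a unique solution in this ball. For this solution, $H(\omega)+\beta_0+\eta+\sum c\,b$ is closed. By~\eqref{eq:FH} this means
\begin{equation}\label{eq:sources}
F(\omega)+\sum w\,\Theta+\dd\eta=0.
\end{equation}
The sum runs over all shells, and $w\ge0$ is the weight from Lemma~\ref{lem:cluster} multiplied by the coefficient of the cluster. In particular, $w\le W$ on both shells of each circle. By uniqueness, and compactness of $C^{1,\alpha}\subset C^1$, the pair $(\omega,w)$ depends continuously on $\eta$ in the weak topology.

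Equation~\eqref{eq:sources} shows that $F(\omega)=0$ on the tubes $\{|x|<R\}$. Hence Proposition~\ref{prop:neck} applies to every circle, once $a_1$ and $a_3$ are large. Let $\eta'$ be the sum of the forms it produces. Each cell meets boundedly many shells, so
\[ \|\eta'\|\le C\big(\sigma^{-4}P^CR^{1/2}+\mu R^{-a}\big)\le1 \]
for $1\ll a_1\ll a_2$. The Schauder--Tychonoff theorem gives $\eta\in\mathcal{K}$ with $\eta'=\eta$. Insert the corresponding necks into the graph of $\omega$ at all circles with $w>0$. By~\eqref{eq:sources} and Proposition~\ref{prop:neck}(2), $\phi$ vanishes on the resulting closed $C^{1,\alpha}$-immersed manifold $M$. It is smooth by elliptic regularity.

By Propositions~\ref{prop:cycle}(2) and~\ref{prop:branched}(3), $M-mm_0\tau$ is the boundary of a $5$-current of mass $O(k^7\eps^{-d})$. In the original metric of $Y$ this mass is $O(k^2\eps^{-d})=O(m_0/k)$. Letting $\sigma\to0$ proves the theorem.
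\end{proof}

\section{Consequences and examples}\label{sec:examples}

\begin{corollary}\label{cor:hodge}
Let $\phi$ be a closed $\Gt$-structure on a closed manifold $Y$. There is a neighbourhood of $[\phi]$ in $H^3(Y,\R)$ in which a rational class $a$ has a positive multiple dual to a non-empty closed coassociative submanifold if and only if $a\cup[\phi]=0$.
\end{corollary}
\begin{proof}
The condition is necessary because $\int_M\phi\wedge\alpha=0$ for every $1$-form $\alpha$. Conversely, suppose that $[\tau]\cup[\phi]=0$. Since $\cdot\wedge\phi\colon\Lambda^2\to\Lambda^5$ is an isomorphism, $\tau\wedge\phi=\dd(\beta\wedge\phi)$ for some $2$-form $\beta$. Then $(\tau-\dd\beta)\wedge\phi=0$. Such representatives can be chosen linearly on $\ker(\cdot\cup[\phi])$. Add to $\phi$ the representative of $a-[\phi]$. The sum is strictly positive for $a$ near $[\phi]$ by Example~\ref{ex:positive}, and Theorem~\ref{thm:main} applies.
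\end{proof}

\begin{corollary}\label{cor:main}
Suppose in addition that $b_1(Y)=0$, as is the case if the holonomy is $\Gt$. Then $Y$ contains infinitely many closed connected immersed coassociative submanifolds. Their union is dense and their classes span $H_4(Y,\mathbb{Q})$. There is a sequence of closed coassociatives whose normalised volume measures converge to that of $Y$.
\end{corollary}
\begin{proof}
Since $H^6(Y,\R)=0$, Corollary~\ref{cor:hodge} applies to all rational classes in an open set. Taking classes that tend to $[\phi]$ and a diagonal sequence in Theorem~\ref{thm:main}, we obtain $M_j/m_j\to\phi$. Testing against $f\,{*\phi}$ gives $m_j^{-1}\int_{M_j}f\to7\int_Yf$ for every smooth function $f$. So the union of the components of the $M_j$ is dense, and there are infinitely many of them.
\end{proof}

\begin{example}
Corollary~\ref{cor:main} applies to all generalised Kummer constructions with holonomy $\Gt$ and to all their deformations, however far from the orbifold limit. This includes the irrational resolution parameters discussed at the end of~\cite[Section~4]{Gut}. In contrast to the examples of~\cite{Gut}, our submanifolds spread over the whole manifold.
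\end{example}

\begin{example}
A flat torus $T^7$ with rational $[\phi]$ contains a coassociative dual to a multiple of $[\phi]$. A very general flat torus contains no closed coassociative, since no non-zero rational class satisfies $a\cup[\phi]=0$. So the hypothesis on $b_1$ in Corollary~\ref{cor:main} cannot be dropped.
\end{example}

\begin{remark}
For holonomy $\Gt$ it follows that the classes and volumes of the coassociatives determine $[*\phi]$, and that the coassociative inequalities of Halverson and Morrison cut out a cone in $H^4(Y,\R)$ which contains no line. Our argument gives no effective bound for the multiples $m_j$. It also leaves open whether the $M_j$ can be chosen to be embedded.
\end{remark}

\appendix
\section{The neck estimate}\label{sec:neck}

This section proves Proposition~\ref{prop:neck}. For $w=0$ take $\eta_i=0$. Otherwise put $r\coloneqq w^{1/3}$. Both $\lesssim$ and $O(\cdot)$ now allow a factor $P^C$.

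\smallskip\noindent\textbf{Step 1: the approximate neck.}
Let $\hat\omega_i$ be $\omega_i$ cut off between $|x|=R/2$ and $|x|=3R/4$. By interior regularity it is smooth, with derivatives at most $\delta R^{-C}$. The graphs $\hat A_i$ of these forms are coassociative for $|x|\le R/2$ and meet along a circle $\hat\gamma$ close to $\gamma$. Identify a neighbourhood of $\hat\gamma$ with its normal bundle, by a map whose derivative along $\hat\gamma$ is the identity, so that both $\hat A_i$ become subbundles. In the fibre over $s$ place $rL_s$, where $L_s$ is the neck of Lemma~\ref{lem:lawlor} for the two tangent planes. The ends of the resulting manifold are graphs of forms $\hat\omega_i+\nu_i$ over $A_i$. Replace them by the graphs of $\omega_i+\chi\nu_i$. This defines $M_0\cong S^1\times S^2\times I$.

Let $\varrho$ equal $|x|$ on the ends, and be comparable to $r$, up to powers of $P$, in the middle. The forms $F(\omega_i)$ and $\Theta_i$ vanish for $|x|<R$. So
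\[ e\coloneqq\phi|_{M_0}-\textstyle\sum_i\big(F(\omega_i)+w\Theta_i\big) \]
is a closed $3$-form on $M_0$, supported in $\{\varrho\le2R\}$. We claim that
\begin{equation}\label{eq:error}
|e|\lesssim w\varrho^{-2},
\end{equation}
with the corresponding scaled H\"older bound.

With coefficients frozen at a point of $\hat\gamma$, the neck is exactly coassociative. In the middle, unfreezing costs $O(r)$. On the ends we have $|\nabla^j\nu_i|\lesssim w\varrho^{-2-j}$. Since the value of $F$ at $\nu_i=0$ has been subtracted, unfreezing costs $O(\varrho|\nabla\nu_i|+|\nu_i|)$. Where $\varrho$ is comparable to $R$, we have $\nu_i=\pm w(\Omega+*\Omega)+O(w/R)$, with $*$ taken in the flat Fermi coordinates. Moreover, $\dd(\chi(\Omega+*\Omega))=\dd\chi\wedge\Omega$, and the nonlinear terms are $O(\delta R^{-C}w)$. This proves~\eqref{eq:error}.

\smallskip\noindent\textbf{Step 2: a small primitive.}
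Integration of $e$ over the spheres gives a closed $1$-form on $S^1\times I$ of size $O(w)$, which vanishes near both ends. Consider the half of a slice $\{s\}\times S^2\times I$ that lies between the waist and the $i$-th end. Close it up by the corresponding $3$-disc in the graph of $\omega_i$ and by the solid ellipsoid spanning the waist. By Stokes' theorem, the integral of $\phi|_{M_0}-F(\omega_i)$ over this half is the flux through the ellipsoid, suitably oriented. Up to $O(wr)$ this equals the integral of $w\Theta_i$, because equality holds for frozen coefficients. For the whole slice the two fluxes cancel exactly, as do the two integrals of $w\Theta_i$.

The $1$-form is therefore $\dd m$ for a function $m$ that vanishes near both ends and satisfies $|m|\lesssim w\varrho$. The form $e-\dd(m\Omega)$ still satisfies~\eqref{eq:error}, and its integrals over the spheres vanish.

Cover $M_0$ by overlapping dyadic regions in $\varrho$. Up to distortion $P^C$, each is the product of $S^1$ with a sphere and an interval of size $\varrho$. On such a region, a closed form of degree two or three whose integrals over the spheres vanish has a primitive with the same property and with $L^2$-norm $\lesssim\varrho$ times its own. This follows from the spectral gap of $S^2$ and from $H^1(S^2)=0$; forms pulled back from $S^1\times I$ are integrated along the interval.

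Choose such primitives of $e-\dd(m\Omega)$, taking zero on the outermost regions. On overlaps they differ by exact forms, to which the same estimate applies. Patching with a partition of unity and adding $m\Omega$ gives $e=\dd\beta$, where $\beta$ is supported in $\{\varrho\le3R\}$ and
\[ \|\beta\|_{L^2}^2\lesssim\sum_{\varrho\text{ dyadic}}(w/\varrho)^2\varrho^3\lesssim w^2R. \]

\smallskip\noindent\textbf{Step 3: the correction.}
On $\{\varrho\ge R/4\}$ use the metric of $A_i$, and let the graph of $\nu$ over $M_0$ be the graph of $\omega_i+\chi\nu_i+\nu$ over $A_i$. On $\{\varrho\le R/8\}$, where $M_0$ is smooth, use its own metric and exponential map. Interpolate in between. Define $H(\nu)$ as in Section~\ref{sub:coass}, by integrating from $M_0$. It vanishes wherever $\nu$ does, and its linear part differs from the identity by $O(\delta R^{-C})$. Both $H$ and $\dd H$ involve only first derivatives of $\omega_i$ and $\nu$.

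Cap off $\{\varrho\le5R\}$ to $S^1\times S^3$, and cut off $H(\nu)-\nu$ beyond $\varrho=4R$. Rescale lengths by $1/r$ and $\phi$ by $1/w$. Then the local geometry is bounded by $P^C$. Use the norms
\[ \|\nu\|_{L^2}+\|\nu\|_{C^{1,\alpha}}\qquad\text{and}\qquad\|\vartheta\|_{L^2}+\|\dd\vartheta\|_{C^{0,\alpha}} \]
for self-dual forms and for errors, respectively. The $L^2$-norm of $2$-forms is conformally invariant, so $\beta$ now has norm $\lesssim R^{1/2}$. By Lemma~\ref{lem:L2} and the interior estimate, the linear map that sends $\vartheta$ to the self-dual $\nu$ with $\nu+\vartheta$ exact has norm $\lesssim1$, whatever the volume. On a ball of small radius $c$, the map $\nu\mapsto H(\nu)-\nu$ has Lipschitz constant $\lesssim c+\delta R^{-C}$. The contraction principle gives a unique $\nu$ of norm $\lesssim R^{1/2}$ for which $\beta+H(\nu)$ is exact.

In the original scale, $\|\nu\|_{L^2}\lesssim wR^{1/2}$. Near the shells, $\nu$ solves $\dd H(\nu)=-e$ and has small gradient. Interior Schauder estimates, in which the nonlinear terms are absorbed, give $\|\nu\|_{C^{1,\alpha}}\le R^{-C}w$ there.

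\smallskip\noindent\textbf{Step 4: cutting off.}
The required neck is the graph of $\chi\nu$ over $M_0$, where $\chi$ is extended by $1$ across the middle. On it, $\phi$ pulls back to
\[ \textstyle\sum_i\big(F(\omega_i)+w\Theta_i\big)+\dd\big(\beta+H(\chi\nu)\big), \]
which vanishes for $\varrho\le R$. By Step~2, on each region $\{R/2\le|x|\le3R\}$ we can write $\beta+H(\nu)=\dd\alpha_i$ with $\|\alpha_i\|_{L^2}\lesssim wR^{3/2}$. Then
\[ \eta_i\coloneqq\beta+H(\chi\nu)-\dd(\chi\alpha_i) \]
is supported in the shell and satisfies (1) and (2).

For $w>0$ the identifications above can be chosen continuously in $(\omega_1,\omega_2,w)$, and we take $\beta$ and $\alpha_i$ of least $L^2$-norm. Continuity then follows from the uniqueness of $\nu$ and from compactness. At $w=0$ it follows from (1). \qed

\end{document}
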